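\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{parskip}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true, urlcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qs}[thm]{Question}

\newcommand{\Qed}{\hfill \qedsymbol \medskip}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\dd{\mathrm{d}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\pagestyle{headings}

\title[Distance between eggbeater pairs and commuting Hamiltonians]{Uniform distance between eggbeater pairs and Poisson commuting Hamiltonians}
\author{Claude}
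\date{Autonomous unpublished manuscript}


\begin{abstract}
On every symplectic manifold of dimension at least four we construct pairs of functions with values in $[0,1]$
whose Poisson bracket is arbitrarily small, but whose uniform distance from all Poisson commuting pairs is $1/2$, the largest possible value.
Thus the symplectic analogue of Lin's theorem on almost commuting matrices, proved by Zapolsky for surfaces, fails in all higher dimensions.
On irrational tori we also find almost commuting Hamiltonian diffeomorphisms which are arbitrarily Hofer-far from commuting ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M, \omega)$ be a symplectic manifold of dimension $2n$. All functions in this text are smooth.
The Hamiltonian vector field of $H : M \to \RR$ is given by $\omega(X_H, \cdot) = \dd H$, and the Poisson bracket by $\{F, G\} = \dd F (X_G)$.
We write $\| \cdot \|$ for the uniform norm and compare pairs of functions using
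\[
  \dist \big( (F, G), (F', G') \big) = \max \big( \|F - F'\|, \|G - G'\| \big).
\]
Denote by $\Comm(M)$ the set of pairs with $\{F', G'\} = 0$. For $b > 0$ put
\[
  \Def (M, b) = \sup \big\{ \dist \big( (F, G), \Comm(M) \big) \; : \; F, G : M \to [0,1], \;\; \|\{F, G\}\| \leq b \big\}.
\]
Constants commute, so $\Def(M, b) \leq 1/2$. The problem of approximating almost commuting functions by commuting ones,
considered in \cite{Zap}, reads as follows.

\begin{qs} \label{Q:main}
  Let $M$ be closed. Does $\Def(M, b)$ tend to zero as $b \to 0$?
\end{qs}

This is the classical-mechanical form of Halmos' problem on almost commuting self-adjoint matrices.
For matrices the answer is positive by a theorem of Lin \cite{Lin}, and a square-root estimate is known \cite{Ka-Sa}.
Zapolsky \cite{Zap} answered Question~\ref{Q:main} positively for closed surfaces, again with an estimate $\Def(M, b) \leq C \sqrt{b}$.
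As far as we know, the question has remained open for all closed manifolds of higher dimension.

Several results point in the same direction as Zapolsky's theorem. If smooth functions $F, G$ are uniform limits of pairs whose brackets
tend to zero, then $F$ and $G$ commute \cite{Ca-Vi, En-Po}. The symplectic quasi-states of Floer theory, which are additive on commuting pairs,
are additive up to an error $C\sqrt{b}$ on pairs with bracket at most $b$ \cite{EPZ}.
In particular, they cannot detect a counterexample.
Buhovsky, Entov and Polterovich \cite{BEP} studied how far the bracket of a pair can be reduced by a perturbation of given size
(see also \cite{Po-Ro}). Their Poisson bracket invariants produce pairs which are far from $\Comm(M)$.
The difficulty in Question~\ref{Q:main} is to make the bracket of such a pair arbitrarily small while $M$ stays fixed.

We show that the answer is negative in the strongest possible sense.

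\begin{thm} \label{T:main}
  Let $(M, \omega)$ be any symplectic manifold of dimension $2n \geq 4$. Fix a non-empty open set $U \subseteq M$ and numbers $b > 0$, $\eta \in (0,1)$.
  There exist $F, G : M \to [0,1]$, compactly supported in $U$, such that $\|\{F, G\}\| \leq b$ and
  every pair $(F', G')$ at distance $\delta < 1/2$ from $(F, G)$ satisfies
  \[
    \|\{F', G'\}\| \geq (1 - \eta) (1 - 2\delta)^2 \, b .
  \]
  In particular, $\Def(M, b) = 1/2$ for all $b > 0$.
\end{thm}

The inequality is sharp up to the factor $1 - \eta$: the pair $F' = \delta + (1 - 2\delta) F$, $G' = \delta + (1-2\delta) G$
lies within $\delta$ of $(F, G)$ and its bracket is $(1-2\delta)^2 \{F, G\}$.
So for our pairs no perturbation does essentially better than a linear contraction towards a constant.
Together with \cite{Zap}, the theorem settles Question~\ref{Q:main} for every closed symplectic manifold:
the answer is positive in dimension two and negative in all higher dimensions.

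There is a parallel question for the group $\Ham(M)$ with Hofer's metric $\dist_H$ and Hofer's norm $\| \cdot \|_H$.
Its matrix prototype is Voiculescu's example of almost commuting unitaries \cite{Voi}.
Write $[f, g] = f g f^{-1} g^{-1}$.

\begin{thm} \label{T:torus}
  Equip $\TT^{2n} = \RR^{2n} / \ZZ^{2n}$ with a linear symplectic form which is not proportional to a rational one.
  For all $\epsilon, R > 0$ there exist autonomous $f, g \in \Ham(\TT^{2n})$ with $\|[f, g]\|_H < \epsilon$
  such that all commuting $f', g' \in \Ham(\TT^{2n})$ satisfy
  \[
    \max \big( \dist_H (f, f'), \dist_H (g, g') \big) > R .
  \]
\end{thm}

Our starting point is Khanevsky's proof \cite{Kha} that eggbeater maps on surfaces of positive genus are Hofer-far from autonomous ones,
which continues the work of Polterovich and Shelukhin \cite{Po-Sh}.
He uses two crossing shears and observes that periodic trajectories in certain homotopy classes are forced to intersect.
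This is impossible for an autonomous flow on a surface, and the trajectories survive large perturbations.
We apply the same reasoning to the two Hamiltonians which generate the shears.
The first one has a non-contractible trajectory which is forced to cross both the minimum and the maximum of the second one.
Such a trajectory survives $C^0$-perturbations and it rules out commutation.
The obstruction does not depend on the speed of the trajectory, whereas the bracket is proportional to it.
We slow the trajectory down by stretching the model, and in dimension at least four a stretched model still fits into $U$ if it is thin enough.

The tools are known ones. Persistence of the trajectory is a theorem of Biran, Polterovich and Salamon \cite{BPS}.
Bounding a Poisson bracket from below by means of trajectories is the idea behind the invariant $pb_4$ of \cite{BEP};
see \cite{EGM} for its relation to Lagrangian tori.
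The embedding of a long thin domain is a variant of the wrapping construction of Lalonde and McDuff \cite{La-Mc}
and of Polterovich (see \cite{Gu}). What is new is that their combination resolves Question~\ref{Q:main}.

\section{Recollection from the Hofer metric and Floer theory} \label{S:recall}

Let $M$ be closed. The Hofer norm of $f \in \Ham(M)$ is
\[
  \|f\|_H = \inf \int_0^1 \big( \max H_t - \min H_t \big) \, \dd t ,
\]
the infimum being taken over Hamiltonians whose time-one map is $f$. The metric $\dist_H (f, g) = \|f g^{-1}\|_H$ is bi-invariant.
If $f_1, f_2$ are the time-one maps of autonomous Hamiltonians $F_1, F_2$, then $\dist_H (f_1, f_2) \leq 2 \|F_1 - F_2\|$.
Let $f, g$ be the time-one maps of $F, G$. Then $f g f^{-1}$ is generated by $G \circ f^{-1}$, hence
\begin{equation} \label{E:commutator}
  \|[f, g]\|_H \leq 2 \|G \circ f^{-1} - G\| \leq 2 \|\{F, G\}\| .
\end{equation}
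We will use Hofer's energy-capacity inequality \cite{Hof}: if the time-one map of a compactly supported Hamiltonian $H_t$ on $\RR^{2n}$
displaces the closed ball of radius $r$, then $\int_0^1 (\max H_t - \min H_t) \, \dd t \geq \pi r^2$.

\medskip

Consider $T^* \TT^n$ with coordinates $q \in \RR^n / \ZZ^n$, $p \in \RR^n$ and the form $\sum \dd q_j \wedge \dd p_j$.
Denote by $\alpha$ the free homotopy class of the loop $t \mapsto \big( q = (t, 0, \ldots, 0), \, p = 0 \big)$.
The following statement is proved by Floer theory for non-contractible orbits.

\begin{thm}[{\cite[Theorem B]{BPS}}] \label{T:BPS}
  Let $H : T^* \TT^n \to \RR$ be compactly supported in $\{|p| < R\}$ and assume that $H \geq R$ on the zero section.
  Then the flow of $H$ has a $1$-periodic trajectory in the class $\alpha$.
\end{thm}

In \cite{BPS} this is stated for $R = 1$. The general case follows by applying it to $H(q, Rp) / R$, whose flow is conjugate to that of $H$.
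See \cite{We} for an extension to all cotangent bundles of closed manifolds.

\begin{cor} \label{Cor:stability}
  Let $V \subseteq T^* \TT^n$ be an open neighborhood of the zero section.
  Suppose that $F : V \to [0,1]$ has compact support contained in $\{|p| < R\}$ and that $F = 1$ on the zero section.
  Let $F' : V \to \RR$ satisfy $\|F - F'\| \leq \delta < 1/2$, and let $\kappa > 0$.
  Then there is a function $\sigma : \RR \to \RR$ with
  \[
    0 \leq \sigma' \leq \frac{(1 + \kappa) R}{1 - 2\delta}
  \]
  such that the flow of $\sigma \circ F'$ has a $1$-periodic trajectory in the class $\alpha$ which is contained in $\supp (F)$.
\end{cor}

Proof:
  choose $\sigma$ with the indicated bound on the derivative so that $\sigma = 0$ on $(-\infty, \delta]$ and $\sigma = R$ on $[1 - \delta, \infty)$.
  Outside $\supp(F)$ we have $F' \leq \delta$, so $H = \sigma \circ F'$ vanishes there and extends by zero to a smooth function on $T^* \TT^n$.
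  On the zero section $F' \geq 1 - \delta$, so $H = R$. Theorem~\ref{T:BPS} provides a trajectory in the class $\alpha$.
  It is not constant, and all points outside $\supp(F)$ are stationary, hence the trajectory lies in $\supp(F)$.
\Qed

The truncation by $\sigma$ makes the argument local. When $V$ is embedded in another manifold,
neither the topology of that manifold nor the values of $F'$ outside $V$ play any role.

\section{Eggbeaters and commuting pairs} \label{S:eggs}

\subsection{Obstruction for commuting functions}

The class $\alpha$ has intersection number one with each of the hypersurfaces
\[
  Y_0 = \{q_1 = 0\}, \qquad Y_1 = \{q_1 = 1/2\} .
\]
Therefore a function which takes small values on $Y_0$ and large values on $Y_1$ cannot be conserved along a trajectory in this class.
We need a quantitative form of this remark.

\begin{prop} \label{P:obstruction}
  Let $H, G'$ be functions on an open subset of $T^* \TT^n$ and let $\gamma$ be a $1$-periodic trajectory of $H$ in the class $\alpha$.
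  Suppose that $G' \leq c_0$ on $\gamma \cap Y_0$ and $G' \geq c_1$ on $\gamma \cap Y_1$. Then
  \[
    \max_\gamma |\{G', H\}| \geq 2 (c_1 - c_0) .
  \]
\end{prop}

Proof:
  the map $q_1 \circ \gamma : \RR / \ZZ \to \RR / \ZZ$ has degree one, so $\gamma$ meets both $Y_0$ and $Y_1$.
  Pick one intersection point with each. These two points divide $\gamma$ into two arcs, and along each arc $G'$ varies by at least $c_1 - c_0$.
  As $\frac{\dd}{\dd t} G' (\gamma(t)) = \{G', H\} (\gamma(t))$, we get
  $\int_0^1 |\{G', H\} (\gamma(t))| \, \dd t \geq 2 (c_1 - c_0)$.
\Qed

\subsection{An eggbeater pair} \label{S:pair}

Let $n \geq 2$ and write $p = (p_1, \bar{p})$ with $\bar{p} \in \RR^{n-1}$.
The construction depends on positive parameters $\kappa, A, a$, subject to
\begin{equation} \label{E:thin}
  a \sqrt{n} \leq \kappa A .
\end{equation}
One should think of $A$ as large and of $a$ as very small. Put
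\[
  V (A, a) = \big\{ (q, p) \in T^* \TT^n \; : \; |p_1| < 2A, \;\; |p_j| < a \text{ for } j \geq 2 \big\} .
\]
Choose the following functions, all with values in $[0,1]$:
\begin{itemize}
  \item $h$ on $\RR / \ZZ$, with $h(0) = 0$, $h(1/2) = 1$ and $|h'| \leq 2 + \kappa$;
  \item $u$ on $\RR$, compactly supported in $(-1, 1)$, with $u(0) = 1$ and $|u'| \leq 1 + \kappa$;
  \item $v$ on $\RR$, compactly supported in $(-2, 2)$, with $v = 1$ on $[-1, 1]$;
  \item $\chi, \beta$ on $\RR^{n-1}$, compactly supported in $(-a, a)^{n-1}$, with $\chi(0) = 1$ and $\beta = 1$ on $\supp(\chi)$.
\end{itemize}
Define
\[
  F (q, p) = u (p_1 / A) \, \chi (\bar{p}), \qquad G (q, p) = h (q_1) \, v (p_1 / A) \, \beta (\bar{p}) .
\]
Both functions take values in $[0,1]$ and have compact support in $V(A, a)$.
In the annulus with coordinates $(q_1, p_1)$, the flow of $F$ is a horizontal shear, and where $v = 1$ the flow of $G$ is a vertical one.
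These are the two strokes of an eggbeater.

We record three properties. First, $F = 1$ on the zero section, and by \eqref{E:thin} we have $\supp(F) \subset \{|p| < (1 + \kappa) A\}$.
Second, $G = h(q_1)$ on $\supp(F)$. Third, $F$ does not depend on $q$, and $G$ does not depend on $q_2, \ldots, q_n$, so
\[
  \{F, G\} = - \frac{\partial F}{\partial p_1} \frac{\partial G}{\partial q_1} = - \frac{1}{A} \, u' (p_1 / A) \, h' (q_1) \, \chi (\bar{p}) .
\]
The derivatives of $\chi$ and $\beta$ may be huge, but they do not appear here. Therefore, however small $a$ is,
\begin{equation} \label{E:upper}
  \|\{F, G\}\| \leq \frac{(1 + \kappa)(2 + \kappa)}{A} .
\end{equation}

\begin{prop} \label{P:lower}
  Suppose that $F', G' : V(A, a) \to \RR$ satisfy $\|F - F'\| \leq \delta$ and $\|G - G'\| \leq \delta$, where $\delta < 1/2$. Then
  \[
    \|\{F', G'\}\| \geq \frac{2 (1 - 2\delta)^2}{(1 + \kappa)^2 A} .
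  \]
\end{prop}

Proof:
  apply Corollary~\ref{Cor:stability} with $R = (1 + \kappa) A$.
  We obtain $H = \sigma \circ F'$ and a $1$-periodic trajectory $\gamma \subset \supp(F)$ of $H$ in the class $\alpha$.
  Along $\gamma$ we have $G = h(q_1)$. Hence $G' \leq \delta$ on $\gamma \cap Y_0$ and $G' \geq 1 - \delta$ on $\gamma \cap Y_1$.
  Since $\{G', H\} = \sigma' (F') \, \{G', F'\}$, Proposition~\ref{P:obstruction} gives
  \[
    2 (1 - 2\delta) \leq \max_\gamma |\{G', H\}| \leq \frac{(1 + \kappa)^2 A}{1 - 2\delta} \, \|\{F', G'\}\| ,
  \]
  which is the desired inequality.
\Qed

\subsection{Manifolds of dimension at least four}

It remains to place the model inside $U$. The annulus $\{|p_1| < 2A\}$ has area $4A$, so on a given closed surface this is impossible for large $A$.
Two additional dimensions are enough to wrap the annulus many times around a small one while keeping its layers apart.

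\begin{prop} \label{P:wrap}
  Let $U$ be a non-empty open subset of a symplectic manifold of dimension $2n \geq 4$ and let $A > 0$.
  Then $V(A, a)$ embeds symplectically into $U$ for all sufficiently small $a > 0$.
\end{prop}

Proof:
  an open annulus $\RR / \ZZ \times (-c, c)$ is symplectomorphic to a punctured disk of area $2c$.
  Hence it embeds symplectically into any open rectangle of larger area.
  By this remark and Darboux's theorem, for some $\rho, r > 0$ the set $U$ contains a symplectic copy of
  \[
    Z \times (-r, r)^2 \times (-r, r)^{2n-4}, \qquad Z = \{ (I, \theta) \; : \; |I| < 2\rho, \; \theta \in \RR / \ZZ \} .
  \]
  Here $Z$ carries the form $\dd I \wedge \dd \theta$, and we use coordinates $(X, Y)$ on $(-r, r)^2$ with the form $\dd X \wedge \dd Y$.

  Pick $T > 2A / \rho$, and then $\mu > 0$ so small that $\mu (T + 1) \leq r$ and $\mu^2 \leq \rho$.
  Consider the rectangles
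  \[
    P = \{ (s, t) \; : \; |s| < \rho, \; 0 < t < T \}, \qquad Q = \{ (x, y) \; : \; |x|, |y| < \mu / 2 \}
  \]
  and the map $w : P \times Q \to Z \times (-r, r)^2$ given by
  \[
    I = s + \mu y, \qquad \theta = t \bmod 1, \qquad X = x + \mu t, \qquad Y = y .
  \]
  It is well defined since $|I| < \rho + \mu^2 / 2 < 2\rho$, $|X| < \mu (T + 1) \leq r$ and $|Y| < r$.
  It is symplectic:
  \[
    (\dd s + \mu \, \dd y) \wedge \dd t + (\dd x + \mu \, \dd t) \wedge \dd y = \dd s \wedge \dd t + \dd x \wedge \dd y .
  \]
  Suppose that $(s, t, x, y)$ and $(s', t', x', y')$ have the same image. Then $y = y'$, $s = s'$, the difference $k = t - t'$ is an integer and $x' - x = \mu k$.
  As $|x' - x| < \mu$, we get $k = 0$. Thus $w$ is a symplectic embedding.
  Its product with the inclusion $Q^{n-2} \subset (-r, r)^{2n-4}$ embeds $P \times Q^{n-1}$ into $U$.

  Finally, $V(A, a)$ is the product of an annulus of area $4A$ and $n - 1$ annuli of area $2a$.
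  The rectangle $P$ has area $2 \rho T > 4A$ and $Q$ has area $\mu^2$.
  So $V(A, a)$ embeds into $P \times Q^{n-1}$ whenever $2a < \mu^2$.
\Qed

Now let $U$, $b$ and $\eta$ be as in Theorem~\ref{T:main}. Choose $\kappa > 0$ so small that
\[
  \frac{2}{(1 + \kappa)^3 (2 + \kappa)} \geq 1 - \eta, \qquad \text{and put} \qquad A = \frac{(1 + \kappa)(2 + \kappa)}{b} .
\]
Take $a$ small enough for \eqref{E:thin} and for Proposition~\ref{P:wrap}, and identify $V(A, a)$ with its image in $U$.
Extend the functions $F, G$ of Section~\ref{S:pair} by zero to $M$. By \eqref{E:upper}, $\|\{F, G\}\| \leq b$.
If a pair $(F', G')$ on $M$ lies at distance $\delta < 1/2$ from $(F, G)$, we restrict it to $V(A, a)$ and apply Proposition~\ref{P:lower}:
\[
  \|\{F', G'\}\| \geq \frac{2 (1 - 2\delta)^2}{(1 + \kappa)^3 (2 + \kappa)} \, b \geq (1 - \eta)(1 - 2\delta)^2 \, b .
\]
The right-hand side is positive, so no such pair commutes. This proves Theorem~\ref{T:main}.

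\begin{rmk}
  Assuming that higher brackets are small as well does not help.
  The functions $\chi, \beta$ Poisson commute with every function independent of $q_2, \ldots, q_n$, and each bracket in the variables $(q_1, p_1)$ contributes a factor $1 / A$.
  Hence, for fixed $h, u, v$, every Lie monomial of degree $k$ in $F$ and $G$ has norm at most $C_k b^{k-1}$, with $C_k$ independent of $b$ and $a$.
\end{rmk}

\begin{rmk}
  Counterexamples occur near every commuting pair $(F_0, G_0)$ and at every scale $r > 0$.
  Compose $F_0$ and $G_0$ with functions $\RR \to \RR$ which are $r$-close to the identity and are constant near $F_0(z)$ and $G_0(z)$, respectively, for some $z \in M$.
  The resulting pair commutes and is constant on a neighborhood $U$ of $z$.
  Add to it $(rF, rG)$, where $F, G$ are given by Theorem~\ref{T:main} for the manifold $U$.
  The new pair lies within $2r$ of $(F_0, G_0)$, its bracket is at most $r^2 b$, and its distance from $\Comm(M)$ is at least $r / 2$.
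\end{rmk}

\subsection{A torus}

On an irrational torus one can slow down the two shears without making them thin. For this reason the effect is visible in Hofer's metric.

Let $\omega$ be as in Theorem~\ref{T:torus}. For $m, m' \in \ZZ^{2n}$, the Poisson bracket of the linear functions $m \cdot z$ and $m' \cdot z$ on $\RR^{2n}$
is a constant $B(m, m')$. The matrix of the bilinear form $B$ is, up to sign, inverse to that of $\omega$.
So $B$ is non-degenerate and is not proportional to a rational form.

We claim that $B$ takes arbitrarily small positive values on $\ZZ^{2n} \times \ZZ^{2n}$.
Otherwise each subgroup $B(m, \ZZ^{2n}) \subset \RR$ is cyclic, so each covector $B(m, \cdot)$ is a real multiple of a rational one.
For the standard basis write $B(e_i, \cdot) = s_i r_i$, where $s_i \neq 0$ and the $r_i$ are linearly independent rational covectors.
Then $s_i r_i + s_j r_j = B(e_i + e_j, \cdot)$ is also a multiple of a rational covector, which forces $s_i / s_j \in \QQ$.
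Hence $B / s_1$ is rational, a contradiction.

Put $h(t) = (1 - \cos 2\pi t) / 2$ and consider the shears
\[
  \Phi (x, y) = (x, y - h'(x)), \qquad \Psi (x, y) = (x + h'(y), y)
\]
of the plane. Both fix the origin, and since $h''(0) \neq 0$ their differentials there do not commute.
Hence $[\Phi, \Psi]$ is not the identity and it displaces some closed round disk $D \subset \RR^2$. Let $c > 0$ be the Euclidean area of $D$.

Given $\epsilon$ and $R$, fix $\lambda_0 > 4R / c$. Choose $m, m'$ so that $\tau = B(m, m')$ satisfies
\[
  0 < \tau \leq 1 / \lambda_0, \qquad 8 \pi^2 \lambda_0^2 \tau < \epsilon .
\]
Set $k = \lfloor 1 / (\lambda_0 \tau) \rfloor \geq 1$ and $\lambda = 1 / (k \tau)$, so that $\lambda_0 \leq \lambda \leq 2 \lambda_0$.
Let $f, g \in \Ham (\TT^{2n})$ be the time-one maps of
\[
  F (z) = \lambda h (m \cdot z), \qquad G (z) = \lambda h (m' \cdot z) .
\]
As $|h'| \leq \pi$, inequality \eqref{E:commutator} gives $\|[f, g]\|_H \leq 2 \pi^2 \lambda^2 \tau < \epsilon$.

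\begin{prop} \label{P:powers}
  $\|[f^k, g^k]\|_H \geq c k \lambda$.
\end{prop}

Proof:
  since $\tau \neq 0$, the space $\RR^{2n}$ splits as a linear symplectic product $\RR^2 \times \RR^{2n-2}$ in which the first factor has coordinates
  $x = m \cdot z$, $y = m' \cdot z$ and the form $\tau^{-1} \dd x \wedge \dd y$.
  Because $k \lambda \tau = 1$, the time-$k$ maps of the lifted flows of $F$ and $G$ are $\Phi \times \mathrm{id}$ and $\Psi \times \mathrm{id}$.
  So one Hamiltonian isotopy from the identity to $[f^k, g^k]$ lifts to an isotopy ending at $[\Phi, \Psi] \times \mathrm{id}$.

  The same is then true of every such isotopy. Indeed, a Hamiltonian vector field on the torus has zero mean and its flow preserves volume.
  Therefore the endpoint of a lifted Hamiltonian isotopy has zero mean displacement, and a diffeomorphism of the torus has at most one lift with this property.

  Let $H_t$ be any Hamiltonian with zero mean which generates $[f^k, g^k]$. The time-one map of its lift displaces $D \times \RR^{2n-2}$,
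  and this set contains a ball of radius $r$ with $\pi r^2 = c / \tau$.
  Multiply the lift of $H_t$ by a compactly supported function with values in $[0,1]$ which equals $1$ near the trace of the ball.
  The ball is still displaced, and the oscillation does not increase since $\min H_t \leq 0 \leq \max H_t$.
  By the energy-capacity inequality, $\int_0^1 (\max H_t - \min H_t) \, \dd t \geq c / \tau = c k \lambda$.
\Qed

The use of displacement in the universal cover in this proof follows Lalonde and Polterovich \cite{La-Po}.

Suppose that $f', g'$ commute and lie within Hofer distance $\delta$ of $f, g$, respectively.
By bi-invariance, $\dist_H (f^k, f'^k)$ and $\dist_H (g^k, g'^k)$ are at most $k \delta$.
Since $[f'^k, g'^k]$ is the identity, $\|[f^k, g^k]\|_H \leq 4 k \delta$.
Proposition~\ref{P:powers} now gives $\delta \geq c \lambda / 4 > R$, and Theorem~\ref{T:torus} follows.

\section{Discussion} \label{S:discuss}

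Question~\ref{Q:main} asks for an estimate which is uniform over all pairs.
Our pairs become thinner as $b \to 0$, and they do not converge uniformly.
Following \cite{Ca-Vi}, say that two continuous functions $C^0$-commute if they are the uniform limit of smooth pairs whose brackets tend uniformly to zero.
On a closed surface, Zapolsky's theorem shows that such functions are also the limit of exactly commuting smooth pairs.
Theorem~\ref{T:main} shows that this argument does not extend to higher dimensions, but it does not decide the statement itself.

\begin{qs}
  Let $\dim M \geq 4$. Is every $C^0$-commuting pair of continuous functions a uniform limit of pairs from $\Comm(M)$?
\end{qs}

A counterexample would need a different obstruction. Ours comes with a positive lower bound on the brackets of all nearby pairs,
and a $C^0$-commuting pair admits no such bound.

\medskip

Theorem~\ref{T:torus} is much less general than Theorem~\ref{T:main}.
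A perturbation of a function can be truncated so that it stays inside the thin model, and we have no such operation for a Hofer perturbation of a diffeomorphism.
We therefore leave open the following question, even for surfaces and for tori with the standard form.

\begin{qs}
  For which closed symplectic manifolds is every pair in $\Ham(M)$ with Hofer-small commutator Hofer-close to a commuting pair?
\end{qs}

\end{document}
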